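\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Bb}{\mathbb{B}}
\newcommand{\Cb}{\mathbb{C}}
\newcommand{\Db}{\mathbb{D}}
\newcommand{\Eb}{\mathbb{E}}
\newcommand{\Lc}{\mathcal{L}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\ord}{ord}
\newcommand{\norm}[1]{\left\|#1\right\|}

\begin{document}

\title[Negatively pinched K\"ahler metrics and finite type]{Negatively pinched K\"ahler metrics and finite type without convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Suppose that a smoothly bounded domain in $\Cb^d$ carries a complete K\"ahler metric whose holomorphic bisectional curvature is negatively pinched near the boundary. We prove that the boundary has finite D'Angelo type, with a sharp bound on the type in terms of the curvature. Bracci, Gaussier and Zimmer had obtained finiteness for convex domains. We also prove the converse in $\Cb^2$ and for convex domains. This settles their conjecture: one implication holds in every dimension, and the other holds exactly when $d\le 2$. In addition, a bounded convex domain carries such a metric if and only if it is Gromov hyperbolic, and almost constant negative holomorphic sectional curvature near the boundary characterizes strong pseudoconvexity among all bounded domains with $C^{2,\alpha}$ boundary.
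\end{abstract}

\maketitle

\section{Introduction}

Let $g$ be a K\"ahler metric on a domain $\Omega\subset\Cb^d$. We write $|v|_z^2=\sum g_{i\bar j}(z)v_i\bar v_j$ and
\[
R_{i\bar jk\bar l}=-\partial_k\bar\partial_l g_{i\bar j}+\sum g^{\bar qp}\,\partial_kg_{i\bar q}\,\bar\partial_lg_{p\bar j}.
\]
The \emph{holomorphic bisectional}, \emph{holomorphic sectional} and \emph{Ricci} curvatures at $z$ are
\[
B(v,w)=\frac{R(v,\bar v,w,\bar w)}{|v|_z^2|w|_z^2},\qquad H(v)=B(v,v),\qquad \Ric(w)=\sum_{j=1}^dB(E_j,w),
\]
where $E_1,\dots,E_d$ is a unitary frame. We call $g$ \emph{negatively pinched} on a set if $-a\le B\le -b$ there for some $a,b>0$. ``Near $\partial\Omega$'' means outside a compact subset of $\Omega$.

If $\partial\Omega$ is smooth near $\xi$, with defining function $\rho$, its \emph{D'Angelo type} at $\xi$ is
\[
\tau(\partial\Omega,\xi)=\sup_\gamma\frac{\ord_0(\rho\circ\gamma)}{\ord_0(\gamma-\xi)},
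\]
where $\gamma:(\Cb,0)\to(\Cb^d,\xi)$ runs over the non-constant holomorphic germs.

P. Yang~\cite{Yang} discovered that a polydisk of dimension at least two has no complete negatively pinched K\"ahler metric; see \cite{Zheng,SZ} for extensions. F. Bracci, H. Gaussier and A. Zimmer turned this obstruction into a statement about boundaries.

\begin{theorem}[{\cite[Theorem 1.2]{BGZ}}]\label{thm:BGZ}
Let $\Omega$ be a convex domain with a complete K\"ahler metric that is negatively pinched near $\partial\Omega$. Then there is no complex line in $\Omega$ and no non-constant holomorphic disk in $\partial\Omega$. If $\partial\Omega$ is $C^\infty$, it has finite type.
\end{theorem}

They conjectured that a smoothly bounded pseudoconvex domain has such a metric if and only if it has finite type. Their proof rests on a compactness theorem for convex domains modulo affine maps, and gives no bound on the type.

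Our first result removes convexity and gives the optimal bound. We measure the pinching by a number $\theta>0$ such that
\begin{equation}\label{eq:theta}
B(v,w)\le\theta\,\Ric(w)\qquad\text{for all }v,w\ne0.
\end{equation}
If $-a\le B\le-b$, this holds with $\theta=b/(b+(d-1)a)$, as one sees by taking $E_1$ parallel to $v$. Let $k_\Omega$ be the Kobayashi metric and $\delta$ the Euclidean distance to $\partial\Omega$.

\begin{theorem}\label{thm:main}
Let $\Omega\subset\Cb^d$ be a bounded domain with a complete K\"ahler metric $g$ that is negatively pinched near $\partial\Omega$. Suppose that $\partial\Omega$ is $C^1$ near $\xi\in\partial\Omega$. Let $\theta>0$ satisfy \eqref{eq:theta} near $\xi$, and put
\[
m=\frac1\theta-d+1.
\]
Then $\Omega$ is pseudoconvex, and:
\begin{enumerate}
\item every holomorphic map $\psi:\Db\to\overline\Omega$ with $\psi(0)=\xi$ is constant;
\item for each $\epsilon<1/m$ there is $c>0$ such that $k_\Omega(z;v)\ge c\norm v\delta(z)^{-\epsilon}$ for all $z\in\Omega$ near $\xi$ and all $v\in\Cb^d$;
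\item if $\partial\Omega$ is $C^\infty$ near $\xi$, then $\tau(\partial\Omega,\xi)\le m$.
\end{enumerate}
\end{theorem}

\begin{rem} \
\begin{enumerate}
\item If $-a\le B\le-b$, the type is at most $1+(d-1)(a/b-1)$. In $\Cb^2$ it is thus at most $a/b$.
\item The bound $m$ is attained for every $d\ge2$ and every even type. Part (1) fails for unbounded domains, and it fails if $C^1$ is weakened to Lipschitz. See Appendix~\ref{app}.
\item The lower curvature bound is needed too: K. Broder and H. Gaussier~\cite{BrG} found complete K\"ahler metrics with $B\le-1$ on polydisks.
\item Unbounded convex domains are covered. If such a domain contains no complex line, then in suitable affine coordinates it lies in $\{\re z_j>0\text{ for all }j\}$, and the map $z_j\mapsto1/(1+z_j)$ makes it bounded.
\end{enumerate}
\end{rem}

In the other direction, complete metrics negatively pinched near the boundary were known on strongly pseudoconvex domains~\cite{Kle,KY} and on special weakly pseudoconvex ones, such as Thullen domains~\cite{Bland}. O. Bakkacha~\cite{Bak} showed that on a bounded domain such a metric can be modified to be negatively pinched everywhere. Broder and Gaussier~\cite{BrG} obtained the one-sided bound $B\le-1$ on bounded pseudoconvex domains in $\Cb^2$ with real analytic boundary. The next theorem completes the answer to the conjecture.

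\begin{theorem}\label{thm:conj}
Let $\Omega\subset\Cb^d$ be a bounded pseudoconvex domain with $C^\infty$ boundary. If $d\le2$, or if $\Omega$ is convex, the following are equivalent:
\begin{enumerate}
\item $\partial\Omega$ has finite type;
\item some complete K\"ahler metric on $\Omega$ is negatively pinched near $\partial\Omega$;
\item some complete K\"ahler metric on $\Omega$ is negatively pinched everywhere.
\end{enumerate}
For each $d\ge3$ there is a non-convex $\Omega$ which satisfies (1) but not (2).
\end{theorem}

We claim no novelty for the last sentence. It rests on an observation of J.E. Forn\ae ss and F. Rong~\cite{FR}. Bracci and Gaussier~\cite{BG} proposed the domain of \cite{FR} as a counterexample, and the results of \cite{Bak,WY} confirm this. We include a short proof.

For convex domains no boundary regularity is needed, and we obtain an exact criterion.

\begin{theorem}\label{thm:convex}
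A bounded convex domain has a complete K\"ahler metric that is negatively pinched near the boundary (equivalently, one that is negatively pinched everywhere) if and only if its Kobayashi distance is Gromov hyperbolic.
\end{theorem}

Here the new part is the existence of the metric. The other implication follows by combining \cite{BGZ} and \cite{Zsub}.

Finally, it was asked in \cite{BGZ} whether a bounded domain with $C^k$ boundary, $k>2$, must be strongly pseudoconvex if it has a complete K\"ahler metric for which $H$ tends to a negative constant at the boundary. The answer is yes.

\begin{theorem}\label{thm:spc}
Given $d\ge2$ and $\alpha\in(0,1)$, there is $\epsilon>0$ with the following property. A bounded domain $\Omega\subset\Cb^d$ with $C^{2,\alpha}$ boundary is strongly pseudoconvex if and only if it has a complete K\"ahler metric with $|H+1|\le\epsilon$ near $\partial\Omega$.
\end{theorem}

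The convex case is \cite[Theorem 1.4]{BGZ}; that paper also explains why $C^2$ is not enough. Related characterizations for domains of finite type in $\Cb^2$ appear in \cite{LPW}.

Section~\ref{sec:outline} describes the proofs and states a general existence theorem. Section~\ref{sec:prel} collects background. A volume estimate is proved in Section~\ref{sec:volume} and used in Section~\ref{sec:main} to prove Theorem~\ref{thm:main}. The existence theorem is proved in Section~\ref{sec:exist}, and the remaining theorems in Sections~\ref{sec:conj} and~\ref{sec:spc}.

\section{Outline of the proofs}\label{sec:outline}

Put $V=\log\det(g_{i\bar j})$. Yang's argument uses the strict subharmonicity of $\log|X|^2$ for a holomorphic vector field $X$ along a curve. Condition \eqref{eq:theta} says that even $\log|X|^2-\theta V$ is subharmonic. We apply this on large disks in a complex normal line, so that the growth of $V$ forces every tangent vector to grow. In turn, growth of all tangent vectors improves the growth of $V$, by a refinement of the volume estimate of N. Mok and S.T. Yau~\cite{MY}. The two steps replace an exponent $\epsilon$ in Theorem~\ref{thm:main}(2) by any exponent below $\theta(1+(d-1)\epsilon)$. The fixed point of this map is $1/m$.

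The existence theorem involves two conditions.

\begin{definition}[Zimmer~\cite{Zbig}]\label{def:big}
A domain $\Omega$ has \emph{bounded intrinsic geometry} if it carries a complete K\"ahler metric $g$ with bounded curvature and positive injectivity radius, and a $C^2$ function $\Phi$ such that $|\partial\Phi|_g$ is bounded and the Levi form of $\Phi$ is bi-Lipschitz to $g$.
\end{definition}

A unit vector $\nu$ is an \emph{inward direction} at $\xi\in\partial\Omega$ if, near $\xi$, the domain is the region above a Lipschitz graph in the direction $\nu$.

\begin{definition}\label{def:contr}
A bounded domain $\Omega$ is \emph{contracting} if every $\xi\in\partial\Omega$ has an inward direction $\nu$, a neighborhood $U$, and constants $C,\epsilon,t_0>0$ such that
\[
k_\Omega(z+t\nu;v)\le C\left(\frac{\delta(z)}{t}\right)^{\epsilon}k_\Omega(z;v)
\]
for all $z\in\Omega\cap U$, $\delta(z)\le t\le t_0$ and $v\in\Cb^d$.
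\end{definition}

\begin{theorem}\label{thm:exist}
A contracting domain with bounded intrinsic geometry has a complete K\"ahler metric that is negatively pinched everywhere.
\end{theorem}

Locally, the metric is induced by a holomorphic map into Hilbert space, so its curvature is given by a second fundamental form. The map is a direct sum of pieces, one for each dyadic scale $t$. The piece at scale $t$ makes the second fundamental form non-degenerate where $\delta$ is comparable to $t$, and contraction makes its effect at the other scales summable. We do not claim that the hypotheses of Theorem~\ref{thm:exist} are necessary in general.

\section{Preliminaries}\label{sec:prel}

We write $\norm\cdot$ for Euclidean and Hilbert norms, $\Bb(z;r)$ for Euclidean balls, $\Bb$ for the unit ball of $\Cb^d$, $\Db$ for the unit disk, and $\Lc u$ for the Levi form of $u$. The positive constants $c,C$ may change from line to line, and $X\asymp Y$ means $cY\le X\le CY$.

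\subsection{Charts}
Let $g$ be a complete K\"ahler metric on $\Omega$ with bounded curvature. By results of W.X. Shi and of D. Wu and S.T. Yau (see \cite[Theorem 9]{WY} and \cite[Theorems 6.3 and 7.1]{BGZ}), there are holomorphic maps
\begin{equation}\label{eq:charts}
F_z:\Bb\to\Omega,\qquad F_z(0)=z,\qquad F_z^*g\asymp g_{\rm Euc},
\end{equation}
with constants independent of $z\in\Omega$.

\begin{lemma}\label{lem:basic}
Let $\Omega$ be bounded and let $g$ be a complete K\"ahler metric with $-a\le H\le-b<0$ outside a compact set $K$. Then $|v|_z\asymp k_\Omega(z;v)$, and $V\to+\infty$ at $\partial\Omega$. In particular,
\begin{equation}\label{eq:trivial}
c\norm v\le|v|_z\le C\norm v/\delta(z),\qquad V\le2d\log(1/\delta)+C.
\end{equation}
If $g$ is negatively pinched near $\partial\Omega$, then $\Omega$ is pseudoconvex.
\end{lemma}

\begin{proof}
The curvature is bounded because $H$ is, so \eqref{eq:charts} gives $k_\Omega(z;v)\le C|v|_z$. By the Cauchy estimates, a holomorphic map $\Db\to\Omega$ centered close to $\partial\Omega$ sends a disk of fixed radius into $\Omega\setminus K$. The Ahlfors--Schwarz lemma then gives the reverse inequality near $\partial\Omega$. Elsewhere it holds by compactness.

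Suppose $z_n\to\xi\in\partial\Omega$ and $V(z_n)\le C$. Then $|\det F_{z_n}'(0)|\ge c$, so a subsequence of $F_{z_n}$ converges to a map which sends $0$ to $\xi$ and is invertible near $0$. Hence $\xi\in F_{z_n}(\Bb)\subset\Omega$ for some $n$, which is absurd.

Finally, $\Lc V(w)=-\Ric(w)|w|_z^2$. So under the last hypothesis $\max\{V,A\}$ is a plurisubharmonic exhaustion for large $A$.
\end{proof}

\begin{theorem}[Zimmer~\cite{Zbig}]\label{thm:big}
Let $\Omega$ and $g$ be as in Definition~\ref{def:big}. Then $\Omega$ is pseudoconvex, $|v|_z\asymp k_\Omega(z;v)$, and the maps \eqref{eq:charts} can be chosen injective. Bounded convex domains, and smoothly bounded pseudoconvex domains of finite type in $\Cb^2$, have bounded intrinsic geometry.
\end{theorem}

\subsection{Translations}
Let $\Omega$ be bounded and let $\nu$ be an inward direction at $\xi$. We choose unitary affine coordinates with $\xi=0$ and $\nu=(1,0,\dots,0)$. Then near $\xi$,
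\[
\Omega=\{\rho>0\},\qquad\rho(z)=\re z_1-h(\im z_1,z_2,\dots,z_d),
\]
with $h$ Lipschitz. That $\partial\Omega$ is $C^1$ near $\xi$ means that $h$ can be taken $C^1$. In that case we take $\nu$ to be the inner normal, so $dh(0)=0$.

Put $T_t(z)=z+t\nu$. There are a neighborhood $U$ of $\xi$ and $t_0>0$ such that, for $0<t\le t_0$, we have $T_t(\overline\Omega\cap U)\subset\Omega$ and
\begin{align}
\delta(z+t\nu)&\asymp\delta(z)+t&&(z\in\overline\Omega\cap U),\label{eq:dist}\\
k_\Omega(z+t\nu;v)&\le Ck_\Omega(z;v)&&(z\in\Omega\cap U).\label{eq:mono}
\end{align}
To get \eqref{eq:mono}, restrict a disk centered at $z$ to a fixed smaller disk, so that it stays where the graph description holds, and translate it.

\subsection{Plurisubharmonic functions}
Let $\delta(z;v)$ be the distance from $z$ to $\partial\Omega$ within the line $z+\Cb v$. If $\Omega$ is bounded and pseudoconvex, then $-\log\delta$ and $-\log\delta(\cdot\,;v)$ are plurisubharmonic.

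We use H\"ormander's theorem in the following form~\cite{Hor,Dem}. Let $D\subset\Cb^d$ be a pseudoconvex open set, $g$ a K\"ahler metric on $D$, and $\varphi$ a plurisubharmonic function with $\Lc\varphi\ge g$ as currents. For each $\bar\partial$-closed $(0,1)$-form $\beta$ with $\int_D|\beta|_g^2e^{-\varphi}<\infty$ there is a solution of $\bar\partial f=\beta$ with $\int_D|f|^2e^{-\varphi}\le\int_D|\beta|_g^2e^{-\varphi}$. Integrals are with respect to Lebesgue measure.

\section{A volume estimate}\label{sec:volume}

In this section and the next, $\Omega$, $g$ and $\xi=0$ are as in Theorem~\ref{thm:main}.

\begin{proposition}\label{prop:volume}
Let $\Bb(0;r)\subset U$ and $D=\Omega\cap\Bb(0;r)$. Fix $A>0$, $\epsilon\ge0$ and $0<\kappa<2+2(d-1)\epsilon$. Suppose that $t>0$ and that $g'$ is a K\"ahler metric on $D$ such that $V'=\log\det g'$ is plurisubharmonic and
\[
g'\le At^{-2}g_{\rm Euc},\qquad g'\le A\min\{1,\delta/t\}^{2\epsilon}g.
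\]
Then
\[
V\ge V'+\kappa\log(t/\delta)-C\quad\text{on }\Omega\cap\Bb(0;r/2),
\]
where $C$ does not depend on $t$ or $g'$.
\end{proposition}

\begin{proof}
The function $\chi(x)=\frac\kappa2(x+\sqrt{1+x^2})$ is an increasing diffeomorphism from $\mathbb R$ onto $(0,\infty)$. It satisfies $\kappa x\le\chi(x)\le\kappa\max\{x,0\}+\kappa$ and $\chi''(x)=\frac\kappa2(1+x^2)^{-3/2}$. For $0<s\le t_0$ put
\[
\delta_s=\delta\circ T_s,\quad u=\log(t/\delta_s),\quad\beta=r^2-\norm z^2,\quad f=\chi(u)-V+V'+2\log\beta.
\]
It suffices to bound $f$ from above independently of $s,t,g'$, and then let $s\to0$.

The functions $u$ and $V'$ are bounded above on $D$. By Lemma~\ref{lem:basic}, $f\to-\infty$ at $\partial D$, so $f$ has a maximum at some $p\in D$. If $u(p)\le0$, then $f(p)\le C$ because $g'\le Ag$. Assume $u(p)>0$.

Let $\phi=f(p)+V-V'-2\log\beta$. The smooth function $\tilde u=\chi^{-1}\circ\phi$ satisfies $\tilde u\ge u$, with equality at $p$. As $u$ is plurisubharmonic, $\Lc\tilde u\ge0$ at $p$. Let $q\in\partial\Omega$ be a point nearest to $p+s\nu$. Then
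\[
\tilde u(z)\ge\log t-\log\norm{z+s\nu-q},
\]
again with equality at $p$, so the two sides have the same gradient there. Hence $|\partial\tilde u(n)|=1/(2\delta_s)$ at $p$ for some Euclidean unit vector $n$, and
\[
\Lc\phi(n)\ge\frac{\chi''(u)}{4\delta_s^2}\quad\text{at }p.
\]
On the other hand, $\Lc V\le Cg$, $\Lc V'\ge0$ and $g_{\rm Euc}\le Cg$, so $\Lc\phi\le C\beta^{-2}g$. Since $g'(n,n)\le At^{-2}$, the largest eigenvalue of $g$ relative to $g'$ at $p$ is at least $c\beta^2\chi''(u)e^{2u}$. Since $\delta\le C\delta_s$, every eigenvalue is at least $ce^{2\epsilon u}$. The product of the eigenvalues is $e^{V-V'}$. Therefore, at $p$,
\[
f\le\chi(u)-\log\chi''(u)-\big(2+2(d-1)\epsilon\big)u+C.
\]
By the choice of $\kappa$, the right side is bounded above for $u>0$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

Pseudoconvexity was shown in Lemma~\ref{lem:basic}. Let $\phi$ be a holomorphic curve in the region where \eqref{eq:theta} holds, and let $X$ be a nowhere vanishing holomorphic vector field along $\phi$. Curvature decreases in holomorphic subbundles, so $\partial\bar\partial\log|X|_\phi^2\ge-B(X,\phi')|\phi'|_\phi^2$. Also $\partial\bar\partial(V\circ\phi)=-\Ric(\phi')|\phi'|_\phi^2$. Thus
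\begin{equation}\label{eq:sh}
\log|X|_\phi^2-\theta\,V\circ\phi\quad\text{is subharmonic.}
\end{equation}

Given $L>0$, define $\sigma\in(0,1)$ by $1-\sigma^2=e^{-L}$, and let
\[
S_L=\left\{s=\frac{1+\sigma\zeta}{1-\sigma\zeta}:|\zeta|\le1\right\}.
\]
This is a compact disk in $\{\re s\ge e^{-L}/4\}$. Let $\Eb$ denote the mean over $|\zeta|=1$. If $f$ is subharmonic near $S_L$, then $f(1)\le\Eb f(s)$. Since $\re s=e^{-L}|1-\sigma\zeta|^{-2}$ for $|\zeta|=1$,
\begin{equation}\label{eq:mean}
\Eb\re s=1,\qquad\Eb\log\re s=-L.
\end{equation}
In this section $C$ is independent of $L$, whereas $C_L$ may depend on it.

\subsection{Proof of part (1)}
Suppose $\psi$ is not constant. After restricting and rescaling, it is holomorphic near $\overline\Db$ with values in $\overline\Omega\cap U$. The subharmonic functions $\log t-\log\delta(\psi+t\nu)$ are uniformly bounded above and are non-negative at $0$. As $t\to0$ they tend to $-\infty$ on the open set $\psi^{-1}(\Omega)$. By the sub-mean value inequality, $\psi(\Db)\subset\partial\Omega$. Replacing $\xi$ by a nearby point of this disk, and choosing coordinates and restricting again, we may assume $\psi'(0)\ne0$.

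Let $a=2\,(\partial\rho/\partial z_1)\circ\psi$. This function is continuous, $a(0)=1$, and
\begin{equation}\label{eq:taylor}
\rho(\psi(w)+s\nu)=\re(a(w)s)+o(|s|)\qquad(s\in\Cb,\ s\to0)
\end{equation}
uniformly in $w$. We may assume that $\vartheta=\arg a$ satisfies $|\vartheta|<\pi/4$ on $\overline\Db$.

\medskip\noindent\textbf{Claim.} $\vartheta$ is harmonic. (For smooth boundaries compare \cite{BF}.)

\smallskip
Let $\tilde\vartheta$ be the harmonic extension of $\vartheta|_{\partial\Db}$, and let $\mu$ be a zero-free holomorphic function on $\Db$ with $\arg\mu=-\tilde\vartheta$. By \eqref{eq:taylor},
\[
\lim_{t\to0^+}t^{-1}\delta(\psi+t\mu\nu;\nu)=|\mu|\cos(\vartheta-\tilde\vartheta)
\]
locally uniformly on $\Db$. By pseudoconvexity, $-\log\cos(\vartheta-\tilde\vartheta)$ is therefore subharmonic. It is non-negative, continuous on $\overline\Db$, and zero on $\partial\Db$. So it vanishes, which proves the Claim.

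\medskip
Thus $a\mu>0$, and we can normalize $\mu(0)=1$. Fix $L$. By \eqref{eq:taylor}, for all small $t>0$ and all $s\in S_L$, the map $w\mapsto\psi(w)+ts\mu(w)\nu$ sends $\frac12\Db$ into $\Omega$. Its center is $ts\nu$, and its derivative there is $X(s)=\psi'(0)+ts\mu'(0)\nu$. Lemma~\ref{lem:basic} gives $|X(s)|_{ts\nu}\asymp1$ for small $t$, with constants independent of $L$. By \eqref{eq:sh},
\begin{equation}\label{eq:up}
\Eb V(ts\nu)\le V(t\nu)+C.
\end{equation}

Now apply Proposition~\ref{prop:volume} with $g'=T_t^*g$, $\epsilon=0$ and $\kappa=1$. For small $r$ and $t$ its hypotheses follow from \eqref{eq:trivial}, \eqref{eq:dist}, \eqref{eq:mono} and the plurisubharmonicity of $V$ near $\partial\Omega$. For small $t$ we have $\delta(ts\nu)\le2t\re s$ on $S_L$. Hence, by \eqref{eq:mean},
\[
\Eb V(ts\nu)\ge\Eb V(t(s+1)\nu)+L-C\ge V(2t\nu)+L-C.
\]
With \eqref{eq:up}, this gives $V(t\nu)-V(2t\nu)\ge L-C$ for all sufficiently small $t$. Summing over $t=2^{-j}$, we obtain $V(2^{-n}\nu)\ge n(L-C)-C_L$. For large $L$ this contradicts \eqref{eq:trivial} as $n\to\infty$. \qed

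\subsection{Proof of part (2)}
Part (1) lets us translate in almost tangential directions with a uniform constant.

\begin{lemma}\label{lem:sector}
For each $\eta>0$ there is a neighborhood $U_\eta$ of $\xi$ such that
\[
|v|_{z+s\nu}\le C|v|_z
\]
whenever $z\in\Omega\cap U_\eta$, $z+s\nu\in U_\eta$ and $\re s\ge\eta|s|$. The constant $C$ is independent of $\eta$.
\end{lemma}

\begin{proof}
Choose $r$ with $\norm{dh}<\eta$ on $\Bb(0;3r)$. By part (1) and Montel's theorem, there is a neighborhood $U_\eta\subset\Bb(0;r)$ of $\xi$ such that every holomorphic $\phi:\Db\to\Omega$ with $\phi(0)\in U_\eta$ maps $\frac12\Db$ into $\Bb(0;r)$. On $\frac12\Db$ we then have $\rho(\phi+s\nu)\ge\rho(\phi)+\re s-\eta|s|>0$. So $k_\Omega(z+s\nu;v)\le2k_\Omega(z;v)$, and Lemma~\ref{lem:basic} applies.
\end{proof}

Call $\epsilon\ge0$ \emph{admissible} if $|v|_z\ge c\norm v\delta(z)^{-\epsilon}$ near $\xi$ for some $c>0$. By \eqref{eq:trivial}, $0$ is admissible and the supremum $\epsilon_*$ of the admissible numbers is at most $1$. We will prove
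\begin{equation}\label{eq:boot}
\epsilon_*\ge\theta\big(1+(d-1)\epsilon_*\big).
\end{equation}
This says $m\epsilon_*\ge1$, which is part (2).

Let $\epsilon$ be admissible and $0<\kappa<2+2(d-1)\epsilon$. Proposition~\ref{prop:volume} with $g'=g_{\rm Euc}$ and $t=1$, together with \eqref{eq:trivial}, gives
\begin{equation}\label{eq:V}
\kappa\log(1/\delta)-C\le V\le2d\log(1/\delta)+C\quad\text{near }\xi.
\end{equation}
Fix $L$ and put $\lambda=e^{-L}/8$. For $q\in\partial\Omega$ near $\xi$ and $\norm v=1$, write
\[
W(s)=\log|v|^2_{q+s\nu},\qquad Z(s)=V(q+s\nu).
\]
For $s\in S_L$ let $x=\re s$. The numbers $s-\lambda$ and $2x-s$ lie in a sector $\{\re\zeta\ge\eta|\zeta|\}$, with $\eta>0$ depending only on $L$. So Lemma~\ref{lem:sector} provides $t_1=t_1(L)>0$ such that, for $\norm q<t_1$ and $0<t\le t_1$,
\[
W(ts)\le W(\lambda t)+C,\qquad Z(ts)\ge Z(2xt)-C.
\]
By \eqref{eq:sh}, $W(t)-\theta Z(t)\le\Eb[W(ts)-\theta Z(ts)]$. Therefore
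\begin{equation}\label{eq:onescale}
\theta\,\Eb\big[Z(2xt)-Z(t)\big]\le W(\lambda t)-W(t)+C.
\end{equation}

We integrate \eqref{eq:onescale} against $dt/t$ over $[y,t_1]$, where $y=e^{-Y}$ is small. The integrals telescope, and the terms coming from the end $t_1$ are bounded by $C_L$, uniformly in $q$ and $v$. On the right, Lemma~\ref{lem:sector} gives
\[
\int_y^{t_1}\big(W(\lambda t)-W(t)\big)\frac{dt}t\le\int_{\lambda y}^yW(t)\frac{dt}t+C_L\le(L+\log8)\,W(\lambda y)+C_L.
\]
On the left, \eqref{eq:V} gives
\begin{align*}
\int_y^{t_1}\big(Z(2xt)-Z(t)\big)\frac{dt}t&\ge\int_{2xy}^yZ(t)\frac{dt}t-C_L\\
&\ge\kappa Y\log^+\frac1{2x}-2dY\log^+(2x)-C_L.
\end{align*}
By \eqref{eq:mean}, $\Eb\log^+\frac1{2x}\ge L-\log2$ and $\Eb\log^+(2x)\le2$. Altogether,
\[
W(\lambda y)\ge\frac{\theta\kappa L-C}{L+\log8}\,Y-C_L.
\]
Every point of $\Omega$ close to $\xi$ has the form $q+\lambda y\nu$, and there $\delta\asymp\lambda y$. Letting $L\to\infty$, we conclude that $\epsilon_*\ge\theta\kappa/2$. Taking the supremum over $\kappa$ and $\epsilon$ proves \eqref{eq:boot}. \qed

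\subsection{Proof of part (3)}
It suffices to prove the following lemma, which needs only a $C^1$ boundary.

\begin{lemma}\label{lem:contact}
Let $\gamma:(\Cb,0)\to(\Cb^d,\xi)$ be a holomorphic germ with $\ord_0(\gamma-\xi)=\ell<\infty$. If $|\rho(\gamma(\zeta))|\le A|\zeta|^N$ for some real $A,N>0$, then $N\le m\ell$.
\end{lemma}

\begin{proof}
For small $r>0$, the map $\phi(\zeta)=\gamma(r\zeta)+2Ar^N\nu$ sends $\Db$ into $\Omega\cap\{\delta\le3Ar^N\}$, and $\norm{\phi'(1/2)}\asymp r^\ell$. For $0<\epsilon<1/m$, part (2) gives
\[
cr^{\ell-N\epsilon}\le k_\Omega\big(\phi(1/2);\phi'(1/2)\big)\le4/3.
\]
Letting $r\to0$ shows that $N\epsilon\le\ell$.
\end{proof}

\section{Constructing metrics: Proof of Theorem~\ref{thm:exist}}\label{sec:exist}

Let $g$ and $\Phi$ be as in Definition~\ref{def:big}, let $d_g$ be the distance of $g$, and let $F_z$ be injective charts as in Theorem~\ref{thm:big}. That theorem shows that \eqref{eq:trivial} holds. By Definition~\ref{def:contr} and \eqref{eq:mono}, near each boundary point we have
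\begin{equation}\label{eq:contr}
|v|_{z+t\nu}\le C\min\{1,\delta(z)/t\}^\epsilon|v|_z\qquad(0<t\le t_0).
\end{equation}
Finitely many of these neighborhoods cover $\partial\Omega$, so one $\epsilon$ serves for all. Taking $t=t_0$ shows that $\norm v\le C\delta(z)^\epsilon|v|_z$ on $\Omega$.

\begin{lemma}\label{lem:harnack}
After replacing $F_z(w)$ by $F_z(rw)$ for a fixed $r>0$, we have $\delta\circ F_z\asymp\delta(z)$ and $\norm{F_z-z}\le C\delta(z)^\epsilon$ on $\Bb$.
\end{lemma}

\begin{proof}
The second assertion follows from the first and the preceding inequality. By symmetry, it suffices to find $r_0>0$ such that $d_g(z,z')\le r_0$ implies $\delta(z')\le C\delta(z)$. We may assume that $z$ is close to $\partial\Omega$.

Let $t=M\delta(z)$, with $M$ a large constant. The image of each chart contains a $g$-ball of fixed radius about its center. So, by \eqref{eq:contr}, $A=F_{z+t\nu}^{-1}\circ T_t\circ F_z$ maps a ball of fixed radius, independent of $M$, into $\Bb$. Moreover $\norm{A'(0)}\le CM^{-\epsilon}$. The Cauchy estimates give $\norm{A'(w)}\le C(M^{-\epsilon}+\norm w)$ on half of that ball. Hence we can fix $M$ and $r_0$, independent of $z$, so that $T_t$ is $\frac14$-Lipschitz for $d_g$ on the closed $g$-ball of radius $4r_0$ about $z$.

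Let $d_g(z,z')\le r_0$. If $d_g(z',T_tz')\le r_0$, then $d_g(z,T_tz)\le3r_0$. In that case $T_t$ is a contraction of the closed ball into itself and has a fixed point, which is impossible for a translation. Therefore
\[
r_0<d_g(z',T_tz')\le Ct/\delta(z'),
\]
by \eqref{eq:trivial} and \eqref{eq:dist}. Thus $\delta(z')\le C\delta(z)$.
\end{proof}

Fix $\xi\in\partial\Omega$. A number is \emph{dyadic} if it is an integer power of $2$. The next weight plays the role of the plurisubharmonic functions with large Hessian used by D. Catlin~\cite{Cat}.

\begin{lemma}\label{lem:weight}
For small $r>0$ there is a continuous function $u$ on $D=\Omega\cap\Bb(\xi;r)$ such that $|u+\log\delta|\le C$ and $\Lc u\ge cg$ as currents.
\end{lemma}

\begin{proof}
The function $p_t=\log t-2\log(\delta\circ T_t)$ is plurisubharmonic. By \eqref{eq:dist}, there is $C_0$ with
\[
\Big|\,p_t+\log\delta+|\log(t/\delta)|\,\Big|\le C_0.
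\]
Put $\Lambda=2C_0+5$ and $D_t=\{z\in D:|\log(t/\delta(z))|<\Lambda\}$. By \eqref{eq:contr}, we can fix $M$ so large, and then $r$ so small, that $\Lc(\Phi\circ T_{Mt})\le\frac12\Lc\Phi$ on every $D_t$. On $D_t$ we also have
\[
|\Phi(z)-\Phi(T_{Mt}z)|\le Cd_g(z,T_{Mt}z)\le CMe^\Lambda.
\]
Choose $\eta>0$ with $\eta\,CMe^\Lambda\le1$, and define
\[
u_t=p_t+\eta(\Phi-\Phi\circ T_{Mt}),\qquad u(z)=\max\{u_t(z):t\text{ dyadic},\ z\in D_t\}.
\]
Each $u_t-\frac\eta2\Phi$ is plurisubharmonic on $D_t$. At every point some dyadic $t$ satisfies $|\log(t/\delta)|\le1$, so
\[
-C_0-2\le u+\log\delta\le C_0+1.
\]
If $|\log(t/\delta)|\ge\Lambda-1$, then $u_t+\log\delta\le-C_0-3$, and $t$ does not contribute to the maximum. So $u$ is locally the maximum of a fixed finite family of the $u_t$. Hence $u$ is continuous and $\Lc u\ge\frac\eta2\Lc\Phi$.
\end{proof}

By Lemma~\ref{lem:harnack}, we can choose a small $r'>0$ such that $F_z(\Bb)\subset D$ for all $z\in D'=\Omega\cap\Bb(\xi;2r')$. Below, $Q$ denotes any holomorphic differential operator of order at most two with constant coefficients, and $\norm Q$ is the Euclidean norm of its coefficients.

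\begin{lemma}\label{lem:jets}
There are $N>0$ and a holomorphic map $J:D\to\ell^2$ such that, for $z\in D'$,
\begin{gather*}
\norm{J(z)}\le C\delta(z)^{-N},\qquad\norm{dJ_z(v)}\le C\delta(z)^{-N}|v|_z,\\
\norm{Q(J\circ F_z)(0)}\ge c\,\delta(z)^{-N}\norm Q.
\end{gather*}
\end{lemma}

\begin{proof}
Let $\mathcal H$ be the Hilbert space of holomorphic functions on $D$ with
\[
\norm f_{\mathcal H}^2=\int_D|f|^2\delta^{2N}e^V<\infty,
\]
and let the components of $J$ be an orthonormal basis. Then
\begin{equation}\label{eq:dual}
\norm{Q(J\circ F_z)(0)}=\sup\{|Q(f\circ F_z)(0)|:\norm f_{\mathcal H}\le1\}.
\end{equation}
In the chart $F_z$, the measure defining $\mathcal H$ is comparable to $\delta(z)^{2N}$ times Lebesgue measure. So the two upper bounds follow from the mean value inequality and the Cauchy estimates.

Take $\chi\in C_c^\infty(\Bb)$ with $0\le\chi\le1$ and $\chi=1$ on $\frac12\Bb$. Use $w=F_z^{-1}$ as a coordinate on $F_z(\Bb)$, extend multiples of $\chi(w)$ by zero, and put
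\[
\varphi=2Nu-V+(d+2)\chi(w)\log\norm w^2.
\]
The Levi forms of the last two terms are at least $-Cg$. We can therefore fix $N$, independent of $z$, such that $\Lc\varphi\ge g$. Note that $e^{-\varphi}\ge c\,\delta^{2N}e^V$.

Let $P$ be a polynomial of degree at most two whose coefficients have norm one. H\"ormander's theorem gives $f_0$ with $\bar\partial f_0=\bar\partial(\chi(w)P(w))$ and
\[
\int_D|f_0|^2e^{-\varphi}\le C\delta(z)^{2N}.
\]
The function $f_0$ is holomorphic near $z$, and the pole of $\varphi$ forces it to vanish there to order at least three. So $f=\chi(w)P(w)-f_0$ is holomorphic, $\norm f_{\mathcal H}\le C\delta(z)^N$, and $f\circ F_z$ has the same $2$-jet at $0$ as $P$. The lower bound now follows from \eqref{eq:dual}.
\end{proof}

\begin{proposition}\label{prop:local}
Let $O=\Bb(\xi;r')$. There is a holomorphic map $G$ from $\Omega\cap O$ to a Hilbert space such that
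\[
\norm{G(z)}^2\le C\log(1/\delta(z)),\qquad\norm{dG_z(v)}\le C|v|_z,
\]
and $\norm{Q(G\circ F_z)(0)}\ge c\norm Q$ whenever $F_z(\Bb)\subset O$.
\end{proposition}

\begin{proof}
Let $G$ be the direct sum of the maps $G_t=t^NJ\circ T_t$ over all dyadic $t\le r'$. By Lemma~\ref{lem:jets}, \eqref{eq:dist} and \eqref{eq:contr},
\[
\norm{G_t}\le C\min\{1,(t/\delta)^N\},\qquad\norm{dG_t(v)}\le C\min\{(\delta/t)^\epsilon,(t/\delta)^N\}|v|_z.
\]
Summing the squares shows that $G$ is well defined and satisfies the upper bounds.

Suppose $F_z(\Bb)\subset O$. Since $\norm{dJ(\nu)}\le C\delta^{-N-1}$ on $D'$, Lemma~\ref{lem:harnack} gives
\[
\norm{J\circ T_t-J}\le Ct\,\delta(z)^{-N-1}\quad\text{on }F_z(\Bb).
\]
By the Cauchy estimates and Lemma~\ref{lem:jets},
\[
\norm{Q(G_t\circ F_z)(0)}\ge\left(\frac t{\delta(z)}\right)^N\left(c-C\frac t{\delta(z)}\right)\norm Q.
\]
To conclude, choose a dyadic $t\in[\eta\delta(z),2\eta\delta(z)]$ with $\eta$ small and fixed.
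\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exist}]
Cover $\partial\Omega$ by finitely many balls $O_j$ with maps $G_j$ as in Proposition~\ref{prop:local}. Choose non-negative $\chi_j\in C_c^\infty(O_j)$ with $\sum\chi_j=1$ near $\partial\Omega$, and set
\[
\Psi=\sum_j\chi_j\norm{G_j}^2\in C^\infty(\Omega).
\]
Let $z$ be close to $\partial\Omega$. By Lemma~\ref{lem:harnack}, $F_z(\Bb)\subset O_j$ whenever $F_z(\Bb)$ meets the support of $\chi_j$. Let $\Gamma_z$ be the direct sum of the maps $\sqrt{\chi_j(z)}\,G_j\circ F_z$ over these $j$. In $C^4(\frac12\Bb)$, the Cauchy estimates give
\[
\chi_j\circ F_z-\chi_j(z)=O(\delta(z)^\epsilon),\qquad\norm{G_j\circ F_z}^2=O(\log(1/\delta(z))).
\]
Hence
\begin{equation}\label{eq:glue}
\Psi\circ F_z-\norm{\Gamma_z}^2\to0\quad\text{in }C^4(\tfrac12\Bb)\text{ as }\delta(z)\to0.
\end{equation}

The derivative $d\Gamma_z$ is uniformly bounded on $\Bb$, and $\norm{Q\Gamma_z(0)}\ge c\norm Q$. So at $0$ the metric $\Lc\norm{\Gamma_z}^2$ is uniformly positive and has a uniformly bounded $2$-jet. By the Gauss equation, its curvature there is
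\[
R(v,\bar v,w,\bar w)=-\min_{y\in\Cb^d}\norm{(\partial_v\partial_w-\partial_y)\Gamma_z(0)}^2.
\]
This lies between $-C\norm v^2\norm w^2$ and $-c\norm v^2\norm w^2$. By \eqref{eq:glue}, outside some compact set $K$ the form $\Lc\Psi$ is a negatively pinched K\"ahler metric, bi-Lipschitz to $g$.

It remains to fill in the interior; compare \cite{Bak}. Let $g_0$ be the complex hyperbolic metric of a ball containing $\overline\Omega$, and put $\hat g=\Lc\Psi+Ag_0$. For large $A$, the form $\hat g/A$ is $C^2$-close to $g_0$ on $K$, so there $\hat g$ is positive and has $B<0$. Outside $K$ it also has $B<0$. Indeed, by the Gauss equation for the diagonal in a product, $R(v,\bar v,w,\bar w)$ is subadditive in the metric. Finally, $F_z^*g_0\to0$ in $C^2(\frac12\Bb)$ as $\delta(z)\to0$, by Lemma~\ref{lem:harnack}. So $\hat g$ is negatively pinched near $\partial\Omega$, and hence on all of $\Omega$ by compactness. It is complete because it is bi-Lipschitz to $g$.
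\end{proof}

\section{Proofs of Theorems~\ref{thm:conj} and~\ref{thm:convex}}\label{sec:conj}

Let $\mathbb X_d$ be the space of convex domains in $\Cb^d$ containing no complex line, with the local Hausdorff topology. We use three standard facts, recalled in \cite[Sections 3 and 4]{BGZ}.
\begin{enumerate}
\item[(a)] If $\Omega\in\mathbb X_d$, then $\frac12\le k_\Omega(z;v)\,\delta(z;v)/\norm v\le1$.
\item[(b)] (Frankel) If $p_n\in\Omega\in\mathbb X_d$, there are affine automorphisms $A_n$ such that, along a subsequence, $A_n\Omega\to\Omega_\infty\in\mathbb X_d$ and $A_np_n\to p_\infty\in\Omega_\infty$.
\item[(c)] Convergence in $\mathbb X_d$ implies locally uniform convergence of the Kobayashi metrics.
\end{enumerate}

\begin{theorem}[Zimmer~\cite{Zsub,Zft}]\label{thm:gromov}
The Kobayashi distance of a bounded convex domain $\Omega$ is Gromov hyperbolic if and only if no limit in $\mathbb X_d$ of affine images of $\Omega$ has a non-constant holomorphic disk in its boundary. If $\partial\Omega$ is $C^\infty$, this is equivalent to finite type.
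\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Suppose $\Omega$ has a complete K\"ahler metric negatively pinched near $\partial\Omega$. Let $A_n\Omega\to\Omega_\infty$ and $p\in\Omega_\infty$. If a subsequence of $A_n^{-1}p$ tends to $\partial\Omega$, then $\Omega_\infty$ has a complete negatively pinched K\"ahler metric by \cite[Theorem 2.3]{BGZ}. Otherwise (c) shows that the maps $A_n^{\pm1}$ are bounded, so $\Omega_\infty$ is an affine image of $\Omega$. In either case Theorem~\ref{thm:BGZ} excludes disks in $\partial\Omega_\infty$. So $\Omega$ is Gromov hyperbolic.

Conversely, let $\Omega$ be Gromov hyperbolic. By Theorems~\ref{thm:exist} and~\ref{thm:big}, it is enough to show that $\Omega$ is contracting. Fix $\xi\in\partial\Omega$. A unit vector $\nu$ pointing from $\xi$ to an interior point is an inward direction. We claim that for some $M>1$,
\begin{equation}\label{eq:double}
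\delta(q+Mt\nu;v)\ge2\,\delta(q+t\nu;v)
\end{equation}
for all $q\in\partial\Omega\cap\Bb(\xi;1/M)$, $0<t\le M^{-2}$ and $v\ne0$. Iterating \eqref{eq:double}, and using (a) and \eqref{eq:mono}, gives Definition~\ref{def:contr} with $M^\epsilon=2$.

Suppose \eqref{eq:double} fails for $M=n$ at $(q_n,t_n,v_n)$, for all large $n$. Scale $v_n$ so that $\norm{v_n}=\delta(q_n+t_n\nu;v_n)$, and put $p_n=q_n+nt_n\nu$. By (a), \eqref{eq:dist} and \eqref{eq:mono},
\[
k_\Omega(p_n;v_n)\asymp1,\qquad k_\Omega(p_n;p_n-q_n)\le C.
\]
Choose $A_n$ as in (b). By (c), along a subsequence $dA_n(v_n)\to v_\infty\ne0$ and $A_nq_n\to q_\infty\in\partial\Omega_\infty$. Moreover
\[
A_n(q_n+t_n\nu)=A_nq_n+\tfrac1n(A_np_n-A_nq_n)\to q_\infty.
\]
The disks $q_n+t_n\nu+\Db v_n$ lie in $\Omega$, so $q_\infty+\Db v_\infty\subset\overline{\Omega}_\infty$. The center of this disk is a boundary point, so by convexity the whole disk lies in $\partial\Omega_\infty$. This contradicts Theorem~\ref{thm:gromov}.
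\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:conj}]
Clearly (3) implies (2), and (2) implies (1) by Theorem~\ref{thm:main}. Assume (1). If $d=1$, the Poincar\'e metric gives (3). If $\Omega$ is convex, (3) follows from Theorems~\ref{thm:gromov} and~\ref{thm:convex}.

Let $d=2$ and let $\xi\in\partial\Omega$ have type $n$. By Catlin's estimate \cite[Theorem 1]{Cat}, near $\xi$ we have
\[
k_\Omega(z;v)\asymp\frac{|\partial\rho_z(v)|}{\delta(z)}+\norm v\sum_{l=2}^n\left(\frac{C_l(z)}{\delta(z)}\right)^{1/l}.
\]
Here each $C_l$ is the maximum of the moduli of finitely many functions smooth near $\xi$, and $C_n(\xi)>0$. (Catlin has the tangential component of $v$ in place of $\norm v$; the first term absorbs the difference.) In particular $\norm v\le C\delta(z)^{1/n}k_\Omega(z;v)$. The functions $C_l$ and the coefficients of $\partial\rho$ are Lipschitz. So for $\delta(z)\le t\le t_0$,
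\begin{align*}
k_\Omega(z+t\nu;v)&\le C\left(\frac{|\partial\rho_z(v)|}{t}+\norm v\sum_{l=2}^n\left(\frac{C_l(z)}t\right)^{1/l}+\norm v\right)\\
&\le C\left(\frac{\delta(z)}t\right)^{1/n}k_\Omega(z;v).
\end{align*}
Thus $\Omega$ is contracting, and Theorems~\ref{thm:big} and~\ref{thm:exist} give (3).

For $d\ge3$ we use a variant of the example in \cite{FR}:
\[
\Omega=\Big\{|z_1|^2+|z_2z_3|^2+|z_2|^6+|z_3|^6+\sum_{j\ge4}|z_j|^2<1\Big\}.
\]
This bounded pseudoconvex domain has smooth real analytic boundary, so it has finite type~\cite{DF,DA}. Let $e_1,\dots,e_d$ be the standard basis and $p=\sqrt{1-t}\,e_1$. Affine disks show that $k_\Omega(p;e_2)$ and $k_\Omega(p;e_3)$ are at most $t^{-1/6}$. If $\phi:\Db\to\Omega$ is holomorphic with $\phi(0)=p$ and $\phi'(0)=\lambda(e_2+e_3)$, then $\phi_2\phi_3=\lambda^2\zeta^2+O(\zeta^3)$. Parseval's identity gives $1-t+|\lambda|^4\le1$. Hence $k_\Omega(p;e_2+e_3)\ge t^{-1/4}$. Letting $t\to0$, we see that $k_\Omega$ is not bi-Lipschitz to any Hermitian metric. By Lemma~\ref{lem:basic}, (2) fails.
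\end{proof}

\section{Proof of Theorem~\ref{thm:spc}}\label{sec:spc}

On a bounded strongly pseudoconvex domain with $C^2$ boundary, the Bergman metric is complete and $H$ tends to a negative constant at the boundary~\cite{Kle,KY}. A multiple of it has the required property.

For the converse, recall that the curvature tensor of a K\"ahler metric is recovered from $H$ by polarization. If $H\equiv-1$ at a point, then $-1\le B\le-\frac12$ and $\Ric=-\frac{d+1}2$ there. So we can choose $\epsilon=\epsilon(d,\alpha)$ such that $|H+1|\le\epsilon$ implies negative pinching, and implies \eqref{eq:theta} with a fixed $\theta>1/(d+1+\alpha)$. Theorem~\ref{thm:main} then applies at every boundary point, with $m<2+\alpha$. In particular $\Omega$ is pseudoconvex.

Suppose the Levi form at $\xi$ vanishes on a complex tangent vector $v\ne0$. For a suitable $\lambda\in\Cb$, the curve $\gamma(\zeta)=\xi+\zeta v+\lambda\zeta^2\nu$ makes the second order Taylor polynomial of $\rho\circ\gamma$ vanish. Then $|\rho(\gamma(\zeta))|\le C|\zeta|^{2+\alpha}$, contrary to Lemma~\ref{lem:contact}. \qed

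\appendix

\section{Sharpness of Theorem~\ref{thm:main}}\label{app}

\subsection{The bound on the type}
Let $d\ge2$ and let $p\ge1$ be an integer. The domain
\[
\Omega_p=\{(z,w)\in\Cb\times\Cb^{d-1}:|z|^2+\norm w^{2p}<1\}
\]
has type $2p$ at $(1,0)$. Put
\[
\Phi=-\log\big((1-|z|^2)^{1/p}-\norm w^2\big),\qquad g=\Lc\Phi.
\]
For each automorphism $\varphi$ of $\Db$, the map $(z,w)\mapsto(\varphi(z),\varphi'(z)^{1/2p}w)$ preserves $g$. So it suffices to compute where $z=0$. With $u=z/\sqrt p$,
\[
\Phi=-\log\big(1-|u|^2-\norm w^2\big)+\frac{(p-1)|u|^4}{2(1-\norm w^2)}+O(|u|^6).
\]
Thus along $u=0$ the form $g$ agrees to first order with the metric of the ball, for which $-2\le B\le-1$ and $\Ric=-(d+1)$. In a unitary frame with $E_1$ parallel to $\partial/\partial u$, the only curvature component that differs is $R_{1\bar11\bar1}$. It is smaller by $2(p-1)(1-\norm w^2)$. Hence
\[
-2p\le B\le-1,\qquad\Ric\ge-(2p+d-1).
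\]
The function $-e^{-\Phi}$ is plurisubharmonic, so the exhaustion $\Phi$ satisfies $|\partial\Phi|_g\le1$, and $g$ is complete. Condition \eqref{eq:theta} holds with $\theta=1/(2p+d-1)$, that is, with $m=2p$. So equality holds in part (3), and the threshold $1/m$ in part (2) cannot be raised.

\subsection{The hypotheses on the domain}
The Siegel domain $\{\re z_1>|z_2|^2\}$ is biholomorphic to the ball. The map $(z_1,z_2)\mapsto(z_1,z_1z_2)$ takes
\[
\{\re z_1>|z_1z_2|^2\}
\]
biholomorphically onto it. This unbounded domain has smooth boundary, and the boundary contains the line $z_1=0$.

Similarly, $(z_1,z_2)\mapsto(z_1,\sqrt{z_1}\,z_2)$ takes
\[
\{\re z_1>|z_1||z_2|^2\}
\]
biholomorphically onto the Siegel domain. Near $0$ the boundary is the Lipschitz graph $\re z_1=|\im z_1|\,|z_2|^2(1-|z_2|^4)^{-1/2}$, which contains a disk in $\{z_1=0\}$. The change of variable $z_1\mapsto z_1/(1+z_1)$ makes this domain bounded and keeps the boundary a Lipschitz graph near $0$.

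\end{document}
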